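\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\defeq}{\vcentcolon=}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Mahler inequalities for the Monge--Amp\`ere eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

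\begin{document}
\maketitle

\begin{abstract}
Brandolini, Nitsch, and Trombetti conjectured that simplices minimize the Monge--Amp\`ere eigenvalue among convex bodies of a given volume, and Le conjectured that cubes minimize it among symmetric ones. We prove both conjectures in the plane and determine the equality cases. In every dimension, we prove the second conjecture for zonoids, and the first for polytopes with at most $n+3$ vertices. The inequalities hold for all $L^q$-Sobolev constants of the Monge--Amp\`ere energy, and for $q=1$ they give an explicit sharp bound on the Monge--Amp\`ere torsion of a planar body. The proof adapts the balancing translation used by Mastrantonis for the $L^p$-Santal\'o inequality: in place of one center of polarity, all vertices of a test function are translated at once.
\end{abstract}

\section{Introduction}

This article is about the convex bodies of a given volume on which the Monge--Amp\`ere operator has the smallest eigenvalue. Let $K\subset\R^n$, $n\geq 2$, be a convex body, i.e., a compact convex set with non-empty interior. Denote by $\Cv(K)$ the continuous convex functions on $K$ that vanish on $\partial K$. The \textit{Monge--Amp\`ere energy} of $u\in\Cv(K)$ is
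\begin{equation*}
    E(u)\defeq\int_{\inter K}|u|\dif\mu_u,
\end{equation*}
where $\mu_u(B)\defeq|\partial u(B)|$ is the Monge--Amp\`ere measure, equal to $\det D^2u\dif x$ for smooth $u$. For $q\in(0,\infty)$, set
\begin{equation}\label{lambdaDef}
    \lambda_q(K)\defeq\inf_{0\neq u\in\Cv(K)}\frac{E(u)}{\|u\|_{L^q(K)}^{n+1}},
    \qquad
    \M_q(K)\defeq|K|^{1+\frac{n+1}{q}}\lambda_q(K).
\end{equation}
The second quantity is an affine invariant. The number $\lambda(K)\defeq\lambda_{n+1}(K)$ is the \textit{Monge--Amp\`ere eigenvalue}, and $\M_{n+1}(K)=|K|^2\lambda(K)$. The name comes from the following result, due to Lions \cite{lions} and Tso \cite{tso} for smooth uniformly convex bodies, and to Le in general.

\begin{theorem}{\upshape\cite[Theorem 1.1]{le}}\label{LeThm}
For a convex body $K\subset\R^n$ and $q=n+1$, the infimum in \eqref{lambdaDef} is attained by some $u\in\Cv(K)\cap C^\infty(\inter K)$, which solves $\det D^2u=\lambda(K)|u|^n$.
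\end{theorem}

Brandolini--Nitsch--Trombetti proved that, in contrast with the Faber--Krahn inequality, ellipsoids \textit{maximize} $|K|^2\lambda(K)$ \cite{BNT} (see \cite{le} for non-smooth bodies). The first part of the next conjecture is theirs, and the second is Le's. We write $\Delta_n$ for an $n$-simplex and $Q_n\defeq[0,1]^n$. Symmetric means centrally symmetric.

\begin{conjecture}{\upshape\cite{BNT,le}}\label{Conj}
Let $K\subset\R^n$ be a convex body.
\begin{enumerate}
    \item[\upshape(i)] $|K|^2\lambda(K)\geq|\Delta_n|^2\lambda(\Delta_n)$.
    \item[\upshape(ii)] If $K$ is symmetric, then $|K|^2\lambda(K)\geq|Q_n|^2\lambda(Q_n)$.
\end{enumerate}
\end{conjecture}

To our knowledge, neither part was known for any $n\geq 2$. Our main result settles both in the plane.

\begin{theorem}\label{PlaneThm}
Let $q\in(0,\infty)$, and let $K\subset\R^2$ be a convex body.
\begin{enumerate}
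    \item[\upshape(i)] $\M_q(K)\geq\M_q(\Delta_2)$.
    \item[\upshape(ii)] If $K$ is symmetric, then $\M_q(K)\geq\M_q(Q_2)$.
\end{enumerate}
For the eigenvalue, $q=3$, equality holds in {\upshape(i)} only for triangles and in {\upshape(ii)} only for parallelograms.
\end{theorem}

For $n\geq 3$ we do not settle Conjecture \ref{Conj} for all bodies, but we prove it for two classes. Recall that a \textit{zonotope} is a finite Minkowski sum of segments, and a \textit{zonoid} is a limit of zonotopes.

\begin{theorem}\label{HigherThm}
Let $q\in(0,\infty)$, and let $K\subset\R^n$ be a convex body.
\begin{enumerate}
    \item[\upshape(i)] If $K$ is a polytope with at most $n+3$ vertices, then $\M_q(K)\geq\M_q(\Delta_n)$.
    \item[\upshape(ii)] If $K$ is a zonoid, then $\M_q(K)\geq\M_q(Q_n)$. For $q=n+1$, equality holds only for parallelotopes.
\end{enumerate}
\end{theorem}

Both theorems come from one inequality, valid in all dimensions. For convex bodies $K_0,K_1\subset\R^{n-1}\times\R$ with the same projection onto $\R^{n-1}$, the \textit{fiber sum} \cite{mcmullen} is
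\begin{equation*}
    K_0\oplus K_1\defeq\{(x,s_0+s_1):(x,s_0)\in K_0,\ (x,s_1)\in K_1\}.
\end{equation*}
It is a convex body of volume $|K_0|+|K_1|$. The power of $\lambda_q$ that scales like volume is
\begin{equation}\label{VDef}
    V_q(K)\defeq\lambda_q(K)^{-\frac{q}{n+1+q}},
    \qquad\text{so that}\qquad
    \M_q(K)=\big(|K|/V_q(K)\big)^{1+\frac{n+1}{q}}.
\end{equation}

\begin{theorem}\label{SubaddThm}
Let $q\in(0,\infty)$. For convex bodies $K_0,K_1\subset\R^n$ with the same projection onto $\R^{n-1}$,
\begin{equation*}
    V_q(K_0\oplus K_1)\leq V_q(K_0)+V_q(K_1).
\end{equation*}
In particular, $\lambda(K_0\oplus K_1)^{-1/2}\leq\lambda(K_0)^{-1/2}+\lambda(K_1)^{-1/2}$.
\end{theorem}

Taking for $K_1$ the mirror image of $K_0$ shows that Steiner symmetrization never decreases $\lambda_q$. Note that the inequality goes in the direction opposite to Salani's Brunn--Minkowski inequality, by which $\lambda^{-1/(2n)}$ is superadditive under Minkowski addition \cite{salani}.

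These statements have well-known counterparts for the polar body. The function in $\Cv(K)$ whose graph is the cone with vertex $(p,-1)$ has energy $|(K-p)^\circ|$. Consequently, with the $L^\infty$-norm in \eqref{lambdaDef}, one obtains the volume product $\M_\infty(K)=\inf_p|K||(K-p)^\circ|$. For $q=\infty$, Theorem \ref{PlaneThm} is due to Mahler \cite{mahler}, and the inequality for zonoids to Reisner \cite{reisner}. Theorems \ref{HigherThm}(i) and \ref{SubaddThm} are then results of Meyer--Reisner \cite{meyer-reisner}, who extended the symmetric case of the latter due to Campi--Gronchi \cite{CG1}. Once Theorem \ref{SubaddThm} is available, our reductions to the simplex and the cube follow the pattern of \cite{CG1,CG2,meyer-reisner}. Mahler's conjecture on $\M_\infty$ was recently proved for $n=3$ \cite{CLXX}, and proofs in all dimensions have been announced \cite{openai}. We do not use these results. The bound $\M_q\geq\M_\infty$, through which they apply to finite $q$, is not sharp: for the triangle, $\M_\infty=6.75$, whereas $\M_1\approx 73.9$.

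The idea behind Theorem \ref{SubaddThm} is taken from Mastrantonis's proof of the $L^p$-Santal\'o inequality \cite{mastrantonis}, which in turn builds on \cite{meyer-pajor,meyer-reisner}; see also \cite{MR} for lower bounds in that setting. There the body is translated parallel to the direction of symmetrization until the two halves of its $L^p$-polar have a prescribed ratio of volumes, and the halves are then compared by a theorem of Ball. That argument does not need an involution such as $K^{\circ\circ}=K$, which makes it suitable for $\lambda_q$. The new difficulty is that a convex function carries many ``polar bodies,'' namely the subdifferentials at its vertices, and moving one vertex changes the others' subdifferentials. We split each vertex into an upper and a lower copy, and translate all copies simultaneously so that every half-subdifferential has a prescribed volume. A comparison principle then locates the translated vertices.

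Finally, for $q=1$ the constants in Theorem \ref{PlaneThm} can be computed. Here $\zeta(3)=\sum_{k\geq1}k^{-3}$.

\begin{corollary}\label{TorsionCor}
Let $K\subset\R^2$ be a convex body, and $\kappa\defeq3\zeta(3)/\pi^3$. For $u\in\Cv(K)$,
\begin{equation*}
    \Big(\int_K|u|\Big)^3\leq\kappa^2|K|^4E(u).
\end{equation*}
In particular, if $\det D^2u=1$, then $\int_K|u|\leq\kappa|K|^2$, with equality for triangles. For symmetric $K$ both inequalities hold with $7\kappa/8$ in place of $\kappa$, and the second is an equality for parallelograms.
\end{corollary}

\bigskip
\noindent
\textbf{Organization.}
In \S\ref{outlineSection} we describe the proof of Theorem \ref{SubaddThm} and state the proposition and the three lemmas on which it rests. \S\ref{energySection} expresses the energy through the Legendre transform. The lemmas are proved in \S\ref{balanceSection} and \S\ref{ballSection}, and Theorem \ref{SubaddThm} in \S\ref{subaddSection}. \S\ref{strictSection} contains the strict inequality needed for the equality cases, and \S\ref{torsionSection} the computation behind Corollary \ref{TorsionCor}. Theorems \ref{PlaneThm} and \ref{HigherThm} and the corollary are deduced in \S\ref{finishSection}.

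\section{Inequality}

\subsection{Outline of the proof of Theorem \ref{SubaddThm}}\label{outlineSection}

Points of $\R^n$ are written $p=(x,s)\in\R^{n-1}\times\R$, and dual variables $y=(\eta,r)$. The support function of a compact set $A$ is denoted by $h_A$. A convex body with projection $D\subset\R^{n-1}$ has the form
\begin{equation}\label{fg}
    K=\{(x,s):x\in D,\ -g(x)\leq s\leq f(x)\},
\end{equation}
with $f$ and $g$ concave, and fiber addition is addition of the pairs $(f,g)$. For $t>0$, let $t\cdot K\defeq\{(x,ts):(x,s)\in K\}$. It is convenient to work with
\begin{equation*}
    S_q(K)\defeq\sup\Big\{\int_K|u|^q:u\in\Cv(K),\ E(u)\leq1\Big\}=\lambda_q(K)^{-\frac{q}{n+1}}.
\end{equation*}
Theorem \ref{SubaddThm} will follow by rescaling from the next statement.

\begin{proposition}\label{ConvexProp}
Let $K_0,K_1\subset\R^n$ be convex bodies with the same projection $D$, let $\tau\in(0,1)$, and put $K_\tau\defeq\big((1-\tau)\cdot K_0\big)\oplus(\tau\cdot K_1)$. For $q\in(0,\infty)$,
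\begin{equation*}
    S_q(K_\tau)\leq(1-\tau)S_q(K_0)+\tau S_q(K_1).
\end{equation*}
\end{proposition}

To prove it, we must turn a test function on $K_\tau$ into test functions on $K_0$ and $K_1$. It suffices to do so for functions with finitely many interior vertices. The vertices will move only in the direction $e_n$. We therefore fix distinct points $x_1,\ldots,x_N\in\inter D$ and depths $z_1,\ldots,z_N>0$, and let the last coordinates vary.

\begin{definition}\label{CellDef}
Let $K$ be as in \eqref{fg}. A vector $\mathbf s=(s_1,\ldots,s_N)\in\R^N$ is admissible for $K$ if $s_j<f(x_j)$ for all $j$. In that case, with $\ell_j(y)\defeq\langle x_j,\eta\rangle+s_jr+z_j$, the $j$-th upper cell is
\begin{equation*}
    C_j(K,\mathbf s)\defeq\{y=(\eta,r):r>0,\ \ell_j(y)>h_K(y),\ \ell_j(y)>\ell_k(y)\text{ for all }k\neq j\}.
\end{equation*}
\end{definition}

For $N=1$ and $z_1=1$, this is the interior of the upper half of $(K-(x_1,s_1))^\circ$. No lower bound is imposed on $s_j$, so $(x_j,s_j)$ may lie below $K$.

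The first lemma is the many-point version of the balancing translation of \cite[\S2.4]{mastrantonis}.

\begin{lemma}\label{BalanceLemma}
For any $m_1,\ldots,m_N>0$, there is an admissible $\mathbf s$ with $|C_j(K,\mathbf s)|=m_j$ for all $j$.
\end{lemma}

The second says that averaging balanced positions does not decrease the volume of a cell.

\begin{lemma}\label{VolumeLemma}
Let $K_0,K_1,K_\tau$ be as in Proposition \ref{ConvexProp}, and let $\mathbf s^i$ be admissible for $K_i$, $i=0,1$. Then $\mathbf s^\tau\defeq(1-\tau)\mathbf s^0+\tau\mathbf s^1$ is admissible for $K_\tau$. If $|C_j(K_0,\mathbf s^0)|=|C_j(K_1,\mathbf s^1)|=m_j>0$, then $|C_j(K_\tau,\mathbf s^\tau)|\geq m_j$.
\end{lemma}

The third converts information on volumes into information on positions.

\begin{lemma}\label{ComparisonLemma}
Let $\mathbf s,\mathbf s'$ be admissible for $K$. If $|C_j(K,\mathbf s')|>|C_j(K,\mathbf s)|$ for all $j$, then $s_j'\geq s_j$ for all $j$.
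\end{lemma}

Given a test function on $K_\tau$, Lemma \ref{BalanceLemma} places upper copies of its vertices for $K_0$ and $K_1$ at essentially the same cost in energy. By Lemmas \ref{VolumeLemma} and \ref{ComparisonLemma}, these copies lie on average above the original vertices. In the same way, the lower copies lie on average below them. The chords of the sublevel sets are thus longer on average, which is Proposition \ref{ConvexProp}.

\subsection{The Monge--Amp\`ere energy}\label{energySection}

The formula for $E$ in terms of the Legendre transform is standard. We also need it on half-spaces, so we include a proof.

\begin{lemma}\label{EnergyLemma}
Let $n\geq1$, let $A\subset\R^n\times[0,\infty)$ be compact and non-empty, and let $\Gamma$ be $\R^n$ or a half-space with $0\in\partial\Gamma$. For almost every $y$, the maximum $h_A(y,1)=\max_{(p,z)\in A}(\langle p,y\rangle+z)$ is attained at a single point $(p(y),z(y))$, and
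\begin{equation*}
    \int_\Gamma z(y)\dif y=(n+1)\int_\Gamma\big(h_A(y,1)-h_A(y,0)\big)\dif y.
\end{equation*}
\end{lemma}
\begin{proof}
The convex function $U\defeq h_A(\cdot,1)$ is differentiable almost everywhere. At a point of differentiability the maximizer is unique, with $p(y)=\nabla U(y)$ and $z(y)=U(y)-\langle\nabla U(y),y\rangle$. For $t>0$ we have $h_A(y,t)=tU(y/t)$, so $\partial_th_A(y,t)=z(y/t)$ for almost every $(y,t)$. Since $h_A$ is Lipschitz, Tonelli's theorem gives
\begin{equation*}
    \int_\Gamma\big(h_A(y,1)-h_A(y,0)\big)\dif y=\int_0^1\int_\Gamma z(y/t)\dif y\dif t=\int_0^1t^n\dif t\int_\Gamma z(y)\dif y.\qedhere
\end{equation*}
\end{proof}

For $u\in\Cv(K)$, let $u^*(y)\defeq\max_{p\in K}(\langle p,y\rangle-u(p))$. On $\inter K$, the measure $\mu_u$ is the image of Lebesgue measure under $\nabla u^*$. Lemma \ref{EnergyLemma} for the graph of $|u|$ therefore reads
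\begin{equation}\label{EnergyEq}
    E(u)=(n+1)\int_{\R^n}(u^*-h_K)\dif y.
\end{equation}
In particular, if $u\leq v$ in $\Cv(K)$, then $E(v)\leq E(u)$. For $p\in K$ and $z>0$, integration over level sets gives
\begin{equation}\label{ConeEq}
    (n+1)\int_{\R^n}\big(\langle p,y\rangle+z-h_K(y)\big)_+\dif y=z^{n+1}|(K-p)^\circ|,
\end{equation}
which is finite exactly when $p\in\inter K$.

\begin{lemma}\label{EnvelopeLemma}
Let $A$ be compact, with $K\times\{0\}\subset A\subset K\times[0,\infty)$ and $\int_{\R^n}(h_A(y,1)-h_K(y))\dif y<\infty$. Then there is $u_A\in\Cv(K)$ with
\begin{equation*}
    \conv A=\{(p,z):p\in K,\ 0\leq z\leq|u_A(p)|\}\quad\text{and}\quad u_A^*=h_A(\cdot,1).
\end{equation*}
\end{lemma}
\begin{proof}
The function $u_A(p)\defeq-\max\{z:(p,z)\in\conv A\}$ is convex, lower semicontinuous, and non-positive, and it satisfies both identities. By \eqref{ConeEq} and the integrability assumption, it vanishes on $\partial K$. It is continuous in $\inter K$ by convexity, and at boundary points because it is lower semicontinuous and takes its maximum there.
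\end{proof}

\begin{lemma}\label{BasicLemma}
The functional $V_q$ is positive, finite, translation invariant, increasing under inclusion, and continuous in the Hausdorff metric. For $M\in GL(n,\R)$, $V_q(MK)=|\det M|V_q(K)$.
\end{lemma}
\begin{proof}
By \eqref{EnergyEq} and \eqref{ConeEq}, $E(u)\geq\|u\|_\infty^{n+1}|(K-K)^\circ|$, while cones have finite energy. Thus $0<\lambda_q(K)<\infty$. Translation invariance is clear. Replacing $u$ by $u\circ M^{-1}$ divides $E(u)$ by $|\det M|$ and multiplies $\int|u|^q$ by $|\det M|$, which gives the transformation rule.

Let $K\subset L$ and $u\in\Cv(K)$ with $E(u)<\infty$. Let $A$ be the union of $L\times\{0\}$ and the graph of $|u|$. Then $h_A(\cdot,1)-h_L=(u^*-h_L)_+\leq u^*-h_K$. So $u_A\in\Cv(L)$ satisfies $E(u_A)\leq E(u)$, and $|u_A|\geq|u|$ on $K$. This proves monotonicity. Finally, if $0\in\inter K$, then all bodies close to $K$ lie between $(1-\e)K$ and $(1+\e)K$, and continuity follows.
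\end{proof}

\subsection{Balancing the cells}\label{balanceSection}

The following two arguments are adapted from the classical method of Aleksandrov and Pogorelov for the discrete Monge--Amp\`ere equation; see, e.g., \cite{OP}. In that method the depths of the vertices are the unknowns. Here the depths are fixed and the vertices slide.

\begin{proof}[Proof of Lemma \ref{BalanceLemma}]
For $s<f(x_j)$, let
\begin{equation*}
    P_j(s)\defeq\{y=(\eta,r):r>0,\ h_{K-(x_j,s)}(y)<z_j\}.
\end{equation*}
These sets increase with $s$. They are bounded, because $(x_j,s)\in\inter K$ for $s$ close to $f(x_j)$. Their intersection is empty, so $|P_j(s)|\to0$ as $s\to-\infty$. Their union is an open convex set. It contains the outer normal ray to $K$ at $(x_j,f(x_j))$, on which $r>0$ because $x_j\in\inter D$. Hence $|P_j(s)|\to\infty$ as $s\to f(x_j)$.

Since the $x_j$ are distinct, the sets $\{\ell_j=\ell_k\}$, $j\neq k$, are null. So are the sets $\{\ell_j=h_K\}$, which meet each ray from the origin at most once. It follows that the cells partition $\bigcup_jP_j(s_j)$ up to a null set and, by dominated convergence, that their volumes are continuous in $\mathbf s$.

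Let $\Sigma$ be the set of admissible $\mathbf s$ with $|C_j(K,\mathbf s)|\leq m_j$ for all $j$. It contains every $\mathbf s$ with sufficiently negative coordinates. For $\mathbf s\in\Sigma$ we have $|P_j(s_j)|\leq\sum_km_k$, and so $s_j\leq f(x_j)-\delta$ for some $\delta>0$ independent of $\mathbf s$. Thus $\Sigma$ is closed in $\R^N$ and bounded above in each coordinate, and $\sum_js_j$ attains its maximum on $\Sigma$.

Suppose $|C_j(K,\mathbf s)|<m_j$ at a maximizer. Increasing $s_j$ slightly preserves this inequality and, since $r>0$, can only shrink the other cells. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ComparisonLemma}]
Suppose $J\defeq\{j:s_j'<s_j\}$ is not empty. Write $\ell_j$ and $\ell_j'$ for the affine functions associated with $\mathbf s$ and $\mathbf s'$. If $j\in J$ and $y\in C_j(K,\mathbf s')$, then $\ell_j(y)>\ell_j'(y)>h_K(y)$, and
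\begin{equation*}
    \ell_j(y)>\ell_j'(y)>\ell_k'(y)\geq\ell_k(y)\quad\text{for all }k\notin J.
\end{equation*}
Therefore, up to a null set, $\bigcup_{j\in J}C_j(K,\mathbf s')\subset\bigcup_{j\in J}C_j(K,\mathbf s)$. Both unions are disjoint and of finite volume, so this contradicts the assumption.
\end{proof}

\subsection{The volume of the cells under fiber combination}\label{ballSection}

We use Ball's inequality for the harmonic mean \cite[Theorem 4.10]{ball}, in the weighted form derived in \cite[\S2.5]{mastrantonis}.

\begin{theorem}\label{BallThm}
Let $\tau\in(0,1)$, and let $F_0,F_1,F:(0,\infty)\to[0,\infty)$ be integrable, with $\int F_0>0$ and $\int F_1>0$. Suppose that $F(r)\geq F_0(r_0)^{1-\theta}F_1(r_1)^\theta$ for all $r_0,r_1>0$, where
\begin{equation}\label{rtheta}
    \frac1r=\frac{1-\tau}{r_0}+\frac{\tau}{r_1},\qquad\theta=\frac{\tau r}{r_1}.
\end{equation}
Then $\big(\int F\big)^{-1}\leq(1-\tau)\big(\int F_0\big)^{-1}+\tau\big(\int F_1\big)^{-1}$.
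\end{theorem}

\begin{proof}[Proof of Lemma \ref{VolumeLemma}]
The upper boundary of $K_\tau$ is the graph of $(1-\tau)f_0+\tau f_1$, so $\mathbf s^\tau$ is admissible. For $i\in\{0,1,\tau\}$, denote by $\ell_k^i$ the affine functions associated with $\mathbf s^i$, and by
\begin{equation*}
    C^i(r)\defeq\{\eta\in\R^{n-1}:(\eta,r)\in C_j(K_i,\mathbf s^i)\}
\end{equation*}
the slices of the $j$-th cell. We claim that, under \eqref{rtheta},
\begin{equation}\label{SliceInclusion}
    (1-\theta)C^0(r_0)+\theta C^1(r_1)\subset C^\tau(r).
\end{equation}
Let $y_i=(\eta_i,r_i)\in C_j(K_i,\mathbf s^i)$ for $i=0,1$, and $y\defeq(1-\theta)y_0+\theta y_1$. By \eqref{rtheta}, $(1-\theta)r_0=(1-\tau)r$ and $\theta r_1=\tau r$. So the last coordinate of $y$ is $r$, and for all $x\in\R^{n-1}$ and $a,b\in\R$,
\begin{equation*}
    \langle(x,(1-\tau)a+\tau b),y\rangle=(1-\theta)\langle(x,a),y_0\rangle+\theta\langle(x,b),y_1\rangle.
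\end{equation*}
Consequently, for every $k$,
\begin{equation*}
    \ell_k^\tau(y)=(1-\theta)\ell_k^0(y_0)+\theta\ell_k^1(y_1),
    \qquad
    h_{K_\tau}(y)\leq(1-\theta)h_{K_0}(y_0)+\theta h_{K_1}(y_1).
\end{equation*}
The strict inequalities of Definition \ref{CellDef} thus pass from $y_0$ and $y_1$ to $y$, proving \eqref{SliceInclusion}.

By the Brunn--Minkowski inequality, $|C^\tau(r)|\geq|C^0(r_0)|^{1-\theta}|C^1(r_1)|^\theta$. Theorem \ref{BallThm} now gives $|C_j(K_\tau,\mathbf s^\tau)|^{-1}\leq m_j^{-1}$.
\end{proof}

\subsection{Subadditivity under fiber addition}\label{subaddSection}

\begin{proof}[Proof of Proposition \ref{ConvexProp}]
Let $0\neq u\in\Cv(K_\tau)$ with $E(u)\leq1$. Choose points $(x_j,s_j)\in\inter K_\tau$, $j=1,\ldots,N$, with distinct $x_j$, and put $z_j\defeq|u(x_j,s_j)|>0$. For a body $K$ with projection $D$ and $\mathbf t\in\R^N$, write
\begin{equation*}
    A(K,\mathbf t)\defeq\conv\big((K\times\{0\})\cup\{(x_j,t_j,z_j):1\leq j\leq N\}\big)\subset\R^{n+1}.
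\end{equation*}
If $\mathbf t$ is admissible for $K$, then $h_{A(K,\mathbf t)}(y,0)=h_K(y)$ for $r>0$, and Lemma \ref{EnergyLemma} gives
\begin{equation}\label{HalfEnergy}
    (n+1)\int_{\{r>0\}}\big(h_{A(K,\mathbf t)}(y,1)-h_K(y)\big)\dif y=\sum_jz_j|C_j(K,\mathbf t)|.
\end{equation}
The set $A\defeq A(K_\tau,\mathbf s)$ lies under the graph of $|u|$. By Lemma \ref{EnvelopeLemma} it defines $v\defeq u_A\in\Cv(K_\tau)$, with $u\leq v$ and hence $E(v)\leq1$.

\medskip\noindent\textit{Step 1: translating the vertices.}
Fix $\e>0$. By Lemma \ref{BalanceLemma}, for $i=0,1$ there is $\mathbf s^i$, admissible for $K_i$, such that
\begin{equation}\label{Balanced}
    |C_j(K_i,\mathbf s^i)|=|C_j(K_\tau,\mathbf s)|+\e\quad\text{for all }j.
\end{equation}
By Lemma \ref{VolumeLemma}, $|C_j(K_\tau,\mathbf s^\tau)|>|C_j(K_\tau,\mathbf s)|$ for all $j$, and so $s_j^\tau\geq s_j$ by Lemma \ref{ComparisonLemma}. Now reflect the three bodies and the points in $\R^{n-1}$, repeat the construction, and reflect back. This yields $\mathbf t^0,\mathbf t^1\in\R^N$ for which the analogues of \eqref{HalfEnergy} and \eqref{Balanced} hold on $\{r<0\}$. Altogether,
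\begin{equation}\label{Sandwich}
    (1-\tau)t_j^0+\tau t_j^1\leq s_j\leq(1-\tau)s_j^0+\tau s_j^1\quad\text{for all }j.
\end{equation}
With $e_n$ the unit vector in the $s$-direction and $\R_+\defeq[0,\infty)$, define
\begin{equation*}
    A_i^+\defeq A(K_i,\mathbf s^i)-\R_+e_n,\qquad
    A_i^-\defeq A(K_i,\mathbf t^i)+\R_+e_n,\qquad
    A_i\defeq A_i^+\cap A_i^-.
\end{equation*}
By admissibility, $s\leq f_i(x)$ on $A_i^+$ and $s\geq-g_i(x)$ on $A_i^-$. Hence $A_i$ is a compact convex set with $K_i\times\{0\}\subset A_i\subset K_i\times[0,\infty)$.

\medskip\noindent\textit{Step 2: the energies.}
For $r>0$ we have $h_{A_i}(y,1)\leq h_{A(K_i,\mathbf s^i)}(y,1)$, because $A_i\subset A_i^+$. By \eqref{HalfEnergy}, applied to both $K_i$ and $K_\tau$, and by \eqref{Balanced},
\begin{equation*}
    (n+1)\int_{\{r>0\}}\big(h_{A_i}(y,1)-h_{K_i}(y)\big)\dif y\leq(n+1)\int_{\{r>0\}}(v^*-h_{K_\tau})\dif y+\e\sum_jz_j.
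\end{equation*}
The same holds on $\{r<0\}$, because $A_i\subset A_i^-$. So $u_i\defeq u_{A_i}\in\Cv(K_i)$ is defined, and by \eqref{EnergyEq},
\begin{equation}\label{EnergyBound}
    E(u_i)\leq1+2\e\sum_jz_j.
\end{equation}

\medskip\noindent\textit{Step 3: the integrals.}
The sets $A$, $A_0^\pm$, and $A_1^\pm$ have the same projection along $e_n$, namely
\begin{equation*}
    B\defeq\conv\big((D\times\{0\})\cup\{(x_j,z_j):1\leq j\leq N\}\big).
\end{equation*}
Thus $A=\{\Phi^-\leq s\leq\Phi^+\}$, $A_i^+=\{s\leq\Phi_i^+\}$, and $A_i^-=\{s\geq\Phi_i^-\}$, for functions of $(x,z)\in B$. The function $(1-\tau)\Phi_0^++\tau\Phi_1^+$ is concave. The region under its graph contains $K_\tau\times\{0\}$ and, by \eqref{Sandwich}, the points $(x_j,s_j,z_j)$. It therefore contains $A$. Arguing in the same way from below, we obtain
\begin{equation*}
    (1-\tau)\Phi_0^-+\tau\Phi_1^-\leq\Phi^-\leq\Phi^+\leq(1-\tau)\Phi_0^++\tau\Phi_1^+.
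\end{equation*}
The chord of $A_i$ over $(x,z)\in B$ has length $(\Phi_i^+-\Phi_i^-)_+$. Hence
\begin{align*}
    \int_{K_\tau}|v|^q&=\int_Bqz^{q-1}(\Phi^+-\Phi^-)\dif x\dif z\\
    &\leq\int_Bqz^{q-1}\big[(1-\tau)(\Phi_0^+-\Phi_0^-)_++\tau(\Phi_1^+-\Phi_1^-)_+\big]\dif x\dif z
    =(1-\tau)\int_{K_0}|u_0|^q+\tau\int_{K_1}|u_1|^q.
\end{align*}
By homogeneity, $\int_{K_i}|u_i|^q\leq E(u_i)^{\frac{q}{n+1}}S_q(K_i)$. Using \eqref{EnergyBound} and letting $\e\to0$,
\begin{equation*}
    \int_{K_\tau}|v|^q\leq(1-\tau)S_q(K_0)+\tau S_q(K_1).
\end{equation*}

Finally, let the points $(x_j,s_j)$ run through a dense sequence in $\inter K_\tau$ with distinct $x_j$. Every interior point is a convex combination of terms of the sequence that are arbitrarily close to it. So $|v|$ increases pointwise to $|u|$ as $N\to\infty$, and the last inequality holds for $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SubaddThm}]
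Put $v_i\defeq V_q(K_i)$, $L_i\defeq v_i^{-1}\cdot K_i$, and $\tau\defeq v_1/(v_0+v_1)$. By Lemma \ref{BasicLemma}, $V_q(L_i)=1$, that is, $S_q(L_i)=1$. By Proposition \ref{ConvexProp}, $S_q(L_\tau)\leq1$, that is, $V_q(L_\tau)\leq1$. Since $L_\tau=(v_0+v_1)^{-1}\cdot(K_0\oplus K_1)$, the theorem follows from Lemma \ref{BasicLemma}.
\end{proof}

\subsection{A strict inequality for piecewise affine shears}\label{strictSection}

The approximation in \S\ref{subaddSection} gives no information on equality. For the deformations that we need, a direct computation is available. For a continuous function $a$ on a compact interval $I$, let $\check a(\rho)\defeq\max_{t\in I}(\rho t+a(t))$.

\begin{claim}\label{OneDimClaim}
Let $b$ be concave and piecewise affine on $I$, and let $a\geq b$ be absolutely continuous with $a=b$ on $\partial I$. Then
\begin{equation*}
    \int_\R(\check a-\check b)\dif\rho\leq\frac12\int_I\big((a')^2-(b')^2\big)\dif t,
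\end{equation*}
with equality if $a$ is concave.
\end{claim}
\begin{proof}
Let $l$ be the affine function equal to $a$ on $\partial I$. If $a$ is concave, \eqref{EnergyEq} in dimension one gives
\begin{equation*}
    2\int_\R(\check a-\check l)\dif\rho=E(l-a)=\int_I(a'-l')^2\dif t=\int_I\big((a')^2-(l')^2\big)\dif t.
\end{equation*}
Subtract the same identity for $b$. In general, replace $a$ by its least concave majorant. This leaves $\check a$ unchanged. It replaces $a'$ by its averages on a family of disjoint intervals, and so does not increase $\int(a')^2$.
\end{proof}

\begin{lemma}\label{StrictLemma}
Let $K\subset\R^n$ be an $n$-dimensional polytope, and $I$ its projection onto the first axis. Let $\beta:I\to\R$ be continuous and piecewise affine, but not affine. If both sets $K_\pm\defeq\{p\pm\beta(p_1)e_n:p\in K\}$ are convex, then
\begin{equation*}
    \lambda(K_+)+\lambda(K_-)<2\lambda(K).
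\end{equation*}
\end{lemma}
\begin{proof}
Let $u$ be as in Theorem \ref{LeThm}, and define $v_\pm(p)\defeq u(p\mp\beta(p_1)e_n)$ on $K_\pm$. Let $A_\pm$ be the union of $K_\pm\times\{0\}$ and the graph of $|v_\pm|$. Write $y=(\rho,\omega)\in\R\times\R^{n-1}$, and for fixed $\omega$ set
\begin{equation*}
    a(t)\defeq\max_{w:(t,w)\in K}\big(\langle w,\omega\rangle-u(t,w)\big),
    \qquad
    b(t)\defeq\max_{w:(t,w)\in K}\langle w,\omega\rangle.
\end{equation*}
These functions are concave and satisfy the assumptions of Claim \ref{OneDimClaim}, with $\check a=u^*(\cdot,\omega)$ and $\check b=h_K(\cdot,\omega)$. The functions $h_{A_\pm}((\cdot,\omega),1)$ and $h_{K_\pm}(\cdot,\omega)$ arise in the same way from $a\pm y_n\beta$ and $b\pm y_n\beta$. The latter are concave because $K_\pm$ are convex. By Claim \ref{OneDimClaim},
\begin{align*}
    \sum_\pm\int_\R\big(h_{A_\pm}(y,1)-h_{K_\pm}(y)\big)\dif\rho
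    &\leq\frac12\sum_\pm\int_I\big((a'\pm y_n\beta')^2-(b'\pm y_n\beta')^2\big)\dif t\\
    &=\int_I\big((a')^2-(b')^2\big)\dif t=2\int_\R(u^*-h_K)\dif\rho.
\end{align*}
Integrating in $\omega$, we find that $u_\pm\defeq u_{A_\pm}\in\Cv(K_\pm)$ satisfy $E(u_+)+E(u_-)\leq2E(u)$.

Neither of $v_\pm$ is convex. Indeed, let $\beta'$ jump by $\gamma\neq0$ at $c\in\inter I$. Across the hyperplane $\{p_1=c\}$, the derivative $\partial_1v_\pm$ jumps by $\mp\gamma\,\partial_nu$. This is negative somewhere, because $\partial_nu$ takes both signs on every chord parallel to $e_n$ that meets $\inter K$. Thus $|u_\pm|\geq|v_\pm|$, with strict inequality on a non-empty open set, and
\begin{equation*}
    \int_{K_\pm}|u_\pm|^{n+1}>\int_{K_\pm}|v_\pm|^{n+1}=\int_K|u|^{n+1}.
\end{equation*}
Use $u_\pm$ as test functions in \eqref{lambdaDef}.
\end{proof}

\subsection{The torsion of the triangle and the square}\label{torsionSection}

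In the plane, the partial Legendre transform classically turns $\det D^2u=1$ into Laplace's equation. This leads to the following values.

\begin{lemma}\label{TorsionLemma}
For a triangle $K$ of area one, $\lambda_1(K)^{-1/2}=\kappa$. For a square $K$ of area one, $\lambda_1(K)^{-1/2}=7\kappa/8$. In both cases the solution $u\in\Cv(K)$ of $\det D^2u=1$ has $\int_K|u|=\lambda_1(K)^{-1/2}$.
\end{lemma}
\begin{proof}
We may take $K=\{(x,s):0\leq x\leq1,\ |s|\leq w(x)/2\}$, with $w(x)=2x$ or $w(x)=1$. For $u\in\Cv(K)$ of finite energy, write
\begin{equation*}
    H(x,r)\defeq\max_s\big(sr-u(x,s)\big)=\tfrac12|r|w(x)+\phi(x,r).
\end{equation*}
Then $\phi\geq0$ vanishes for $x\in\{0,1\}$ and tends to $0$ as $|r|\to\infty$. Since $w$ is affine, \eqref{EnergyEq} and Claim \ref{OneDimClaim} give $\frac13E(u)=\frac12\iint\phi_x^2$. For fixed $x$, the measure $u_{ss}$ on the open chord is the image of $\mathrm{d}r$ under $H_r$. Integrating by parts twice,
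\begin{equation*}
    \int|u|\dif s=\frac12\int_\R\Big(\frac{w^2}{4}-H_r^2\Big)\dif r=w(x)\phi(x,0)-\frac12\int_\R\phi_r^2\dif r.
\end{equation*}
Expand $\phi=\sum_{k\geq1}c_k(r)\sin k\pi x$, and let $w_k\defeq\int_0^1w(x)\sin k\pi x\dif x$. Since $\int_\R((c_k')^2+k^2\pi^2c_k^2)\dif r\geq2k\pi c_k(0)^2$,
\begin{equation}\label{FourierEq}
\begin{aligned}
    \int_K|u|-\frac13E(u)&=\int_0^1w(x)\phi(x,0)\dif x-\frac12\iint|\nabla\phi|^2\\
    &\leq\sum_{k\geq1}\Big(w_kc_k(0)-\frac{k\pi}{2}c_k(0)^2\Big)\leq\sum_{k\geq1}\frac{w_k^2}{2k\pi}.
\end{aligned}
\end{equation}

Both inequalities are equalities for $\phi=\sum_k\frac{w_k}{k\pi}e^{-k\pi|r|}\sin k\pi x$. We check that this $\phi$ comes from a function in $\Cv(K)$. On the half-strip $\{r>0\}$, the function $-\phi_r$ is the bounded harmonic function with boundary values $w/2$ at $r=0$ and $0$ on the two sides. By the maximum principle, $0\leq-\phi_r\leq w/2$, and comparison with its translates in $r$ shows that $-\phi_r$ decreases in $r$. So $H=\frac12|r|w+\phi$ is even in $r$, with $H_r(x,0)=0$, and is harmonic in the whole strip. It satisfies $H_{rr}=-H_{xx}\geq0$, and the inequality is strict by the strong maximum principle. Also, $H_r\to\pm w/2$ as $r\to\pm\infty$. Hence $u(x,s)\defeq\sup_r(sr-H(x,r))$ is convex, lower semicontinuous, non-positive on $K$, and zero on $\partial K$, so $u\in\Cv(K)$. Its partial Legendre transform is $H$, and $\det D^2u=-H_{xx}/H_{rr}=1$.

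Optimizing over the multiples of each test function shows that the supremum of the left-hand side of \eqref{FourierEq} is $\frac23\lambda_1(K)^{-1/2}$. For the function just constructed, $E(u)=\int_K|u|$. Therefore
\begin{equation*}
    \lambda_1(K)^{-1/2}=\int_K|u|=\frac32\sum_{k\geq1}\frac{w_k^2}{2k\pi}.
\end{equation*}
For $w=2x$, $|w_k|=2/(k\pi)$ for all $k$. For $w=1$, the same holds for odd $k$, and $w_k=0$ for even $k$.
\end{proof}

\subsection{Finishing the proof}\label{finishSection}

In each proof below, $R$ is the reference body, a simplex or a cube, and
\begin{equation*}
    d(K)\defeq\frac{V_q(R)}{|R|}|K|-V_q(K).
\end{equation*}
By \eqref{VDef}, $d(K)$ has the sign of $\M_q(K)-\M_q(R)$. By Lemma \ref{BasicLemma}, $d$ is continuous and its sign is an affine invariant. By Theorem \ref{SubaddThm}, for fiber sums in any direction,
\begin{equation}\label{DeficitEq}
    d(K_0\oplus K_1)\geq d(K_0)+d(K_1).
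\end{equation}
For $c\in(-1,1)$, let $T_c$ be the tent function on $[-1,1]$ with $T_c(\pm1)=0$ and $-T_c''=\delta_c$.

\begin{proof}[Proof of Theorem \ref{PlaneThm}(i)]
Here $R=\Delta_2$. We may assume that $D=[-1,1]$ in \eqref{fg} and, after a shear, that $g(\pm1)=0$. Then
\begin{equation*}
    f(x)=\alpha_-(1-x)+\alpha_+(1+x)+\int T_c(x)\dif\nu_+(c),
    \qquad
    g(x)=\int T_c(x)\dif\nu_-(c),
\end{equation*}
where $\alpha_\pm\geq0$, and $\nu_+=-f''$ and $\nu_-=-g''$ are non-negative measures on $(-1,1)$. If $K$ is a polygon, these measures have finite support, so $K$ is a finite fiber sum of triangles. By \eqref{DeficitEq}, $d(K)\geq0$. The general case follows by continuity.

Now let $q=3$, and suppose $d(K)=0$ although $K$ is not a triangle. Choose four extreme points of $K$, and make a diagonal of their quadrilateral vertical. Its endpoints lie over a point $c\in(-1,1)$, which belongs to the supports of both $\nu_+$ and $\nu_-$. For small $\delta>0$, let $\nu_\pm^\delta$ be the restrictions of $\nu_\pm$ to $(c-\delta,c+\delta)$, normalized to have mass one. Let $L_\delta$ be the body defined by the pair $(\int T_t\dif\nu_+^\delta(t),\int T_t\dif\nu_-^\delta(t))$.

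For small $\e>0$ we have $\e\nu_\pm^\delta\leq\nu_\pm/2$, so $K=(\e\cdot L_\delta)\oplus L'$ for a convex body $L'$. Since $d\geq0$, \eqref{DeficitEq} forces $d(L_\delta)=0$. Letting $\delta\to0$ gives $d(L)=0$ for the kite $L\defeq\{|s|\leq T_c(x)\}$. But with $\beta=T_c$, the sets $L_\pm$ of Lemma \ref{StrictLemma} are triangles of the same area as $L$. That lemma gives $d(L)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{HigherThm}(ii) and \ref{PlaneThm}(ii)]
Symmetric planar convex bodies are zonoids \cite[\S3.5]{schneider}, so it is enough to prove Theorem \ref{HigherThm}(ii). Here $R=Q_n$. For a convex body $L$ with projection $D$ and $t>0$,
\begin{equation}\label{DeleteEq}
    L+[0,te_n]=L\oplus(D\times[0,t]).
\end{equation}

We show that $d(Z\times Q_{n-k})\geq0$ for every $k$-dimensional zonotope $Z\subset\R^k$, $0\leq k\leq n$, by induction on the number $N$ of generating segments. If $N=k$, the product is a parallelotope. If $N>k$, one generator can be removed so that the remaining zonotope $Z'$ is still $k$-dimensional. Let $Z''$ be the projection of $Z'$ along that generator. By \eqref{DeleteEq}, $Z\times Q_{n-k}$ is the fiber sum of $Z'\times Q_{n-k}$ and an affine image of $Z''\times Q_{n-k+1}$. Both $Z'$ and $Z''$ have fewer than $N$ generators, so \eqref{DeficitEq} completes the induction. Taking $k=n$ and passing to limits, $d\geq0$ on zonoids.

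Now let $q=n+1$, and suppose $d(K)=0$ for a zonoid $K$ that is not a parallelotope. By \eqref{DeleteEq}, \eqref{DeficitEq}, and the inequality just proved, adding a segment to an $n$-dimensional zonoid does not decrease $d$. By continuity, neither does adding a zonoid. Thus $d(K')=0$ whenever $K=K'+K''$ with $K',K''$ zonoids and $\dim K'=n$.

After a translation, $h_K=\int|\langle v,\cdot\rangle|\dif\mu(v)$ for a finite measure $\mu$ on the unit sphere \cite[\S3.5]{schneider}. The support of $\mu$ contains pairwise non-parallel vectors $v_0,\ldots,v_n$ that span $\R^n$. Let $\mu_\delta$ be the sum of the normalized restrictions of $\mu$ to the $\delta$-caps about these vectors. A small multiple of $\mu_\delta$ is at most $\mu$, so for small $\delta$ the zonoid generated by $\mu_\delta$ has $d=0$. Letting $\delta\to0$, the same holds for $\sum_i[-v_i,v_i]$.

The linear dependence among the $v_i$ is unique up to a factor, and involves $k+1\geq3$ of them. So this zonotope is an affine image of $Z\times Q_{n-k}$, where $Z\subset\R^k$ has $k+1$ generators, any $k$ of which are independent. In the induction step above, both fiber summands must then have $d=0$, and $Z''$ is a zonotope of the same kind in $\R^{k-1}$. Repeating this, we arrive at a symmetric hexagon $P$ with $d(P\times Q_{n-2})=0$.

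Place $P$ in the $(e_1,e_n)$-plane, centered at the origin, with a short diagonal parallel to $e_n$ and with projection $[-1,1]$. Its upper and lower boundaries both have corners over $c$ and $-c$, for some $c\in(0,1)$. The function $\beta\defeq\e(T_c-T_{-c})$ is odd. For small $\e>0$, the sheared sets $P_\pm$ are thus symmetric convex polygons, and $P_\pm\times Q_{n-2}$ are zonotopes of the same volume as $P\times Q_{n-2}$. By Lemma \ref{StrictLemma}, one of them has $d<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HigherThm}(i)]
Here $R=\Delta_n$. We prove the statement for every functional $V$ with the properties in Lemma \ref{BasicLemma} and Theorem \ref{SubaddThm}, by induction on $n$. The case $n=1$ is trivial.

For convex bodies $L\subset\R^{n-1}$, the functional $L\mapsto V(\conv((\{0\}\times L)\cup\{e_1\}))$ has the same properties, because forming this pyramid commutes with fiber addition. By induction, $d\geq0$ on every pyramid whose base is the convex hull of at most $n+2$ points.

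Let $K=\conv(K'\cup\{p\})$, where $K'$ is the convex hull of at most $n+2$ points. If $\dim K'<n$, then $K$ is such a pyramid. Otherwise, the volume of $K$, as a function of $p$, tends to infinity with $|p|$ and is affine on each region cut out by the facet hyperplanes of $K'$. Suppose $p$ lies on none of these hyperplanes. Move it in both directions along a line on which the volume is locally constant, until it first meets one of them, at $p^0$ and $p^1$. The bodies $K_i\defeq\conv(K'\cup\{p^i\})$ have the same volume as $K$. If $p=(1-\tau)p^0+\tau p^1$, their fiber combination $K_\tau$ in the direction of the line contains $K$. Hence $d(K)\geq(1-\tau)d(K_0)+\tau d(K_1)$.

We may therefore assume that $p$ lies on a facet hyperplane of $K'$. Then a facet $F$ of $K$ contains at least $n+1$ of the given points. If only one point lies outside $F$, then $K$ is a pyramid as above. Otherwise $K=\conv(F\cup J)$, where $F$ is the convex hull of $n+1$ points and $J$ is a segment, which we take parallel to $e_n$. There are two cases.

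If $J$ is parallel to $F$, write $J=\{x_0\}\times[a,b]$, and let $D$ be the projection of $K$. Comparing sections parallel to $F$,
\begin{equation*}
    K=\conv\big(F\cup\{(x_0,a)\}\big)\oplus\conv\big((D\times\{0\})\cup\{(x_0,b-a)\}\big).
\end{equation*}
If $J$ is not parallel to $F$, then after an affine map $F\subset\{s=0\}$ and $J=[ae_n,be_n]$ with $0<a<b$. For $0\leq a\leq b$, the body $K(a,b)\defeq\conv(F\cup\{ae_n,be_n\})$ is defined by a pair $(bf_1,ag_1)$, with $f_1,g_1$ independent of $a$ and $b$. Thus $K=K(a,a)\oplus K(0,b-a)$.

In both cases $K$ is a fiber sum of two pyramids whose bases are convex hulls of at most $n+2$ points. By \eqref{DeficitEq}, $d(K)\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{TorsionCor}]
By Theorem \ref{PlaneThm} and Lemma \ref{TorsionLemma}, $|K|^4\lambda_1(K)\geq\kappa^{-2}$, and for symmetric $K$, $|K|^4\lambda_1(K)\geq(7\kappa/8)^{-2}$. This is the first inequality. If $\det D^2u=1$, then $E(u)=\int_K|u|$, which gives the second. The cases of equality follow from Lemma \ref{TorsionLemma} by affine invariance.
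\end{proof}

\begin{thebibliography}{99}

\bibitem{ball} K. Ball, \textit{Isometric problems in $\ell_p$ and sections of convex sets}, Ph.D. thesis, University of Cambridge, 1986.

\bibitem{BNT} B. Brandolini, C. Nitsch, C. Trombetti, \textit{New isoperimetric estimates for solutions to Monge--Amp\`ere equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1265--1275.

\bibitem{CG1} S. Campi, P. Gronchi, \textit{On volume product inequalities for convex sets}, Proc. Amer. Math. Soc. 134 (2006), 2393--2402.

\bibitem{CG2} S. Campi, P. Gronchi, \textit{Volume inequalities for $L_p$-zonotopes}, Mathematika 53 (2006), 71--80.

\bibitem{CLXX} S. Chen, Y. Li, D. Xi, Z.-F. Xu, \textit{The Mahler conjecture in three dimensions}, preprint, 2026, arXiv:2605.09334.

\bibitem{le} N.Q. Le, \textit{The eigenvalue problem for the Monge--Amp\`ere operator on general bounded convex domains}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 18 (2018), 1519--1559.

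\bibitem{lions} P.-L. Lions, \textit{Two remarks on Monge--Amp\`ere equations}, Ann. Mat. Pura Appl. (4) 142 (1985), 263--275.

\bibitem{mahler} K. Mahler, \textit{Ein Minimalproblem f\"ur konvexe Polygone}, Mathematica (Zutphen) B 7 (1939), 118--127.

\bibitem{mastrantonis} V. Mastrantonis, \textit{A Santal\'o inequality for the $L^p$-polar body}, arXiv preprint, 2024.

\bibitem{MR} V. Mastrantonis, Y.A. Rubinstein, \textit{Two-dimensional B\l{}ocki, $L^p$-Mahler, and Bourgain conjectures}, arXiv preprint, 2024.

\bibitem{mcmullen} P. McMullen, \textit{New combinations of convex sets}, Geom. Dedicata 78 (1999), 1--19.

\bibitem{meyer-pajor} M. Meyer, A. Pajor, \textit{On the Blaschke--Santal\'o inequality}, Arch. Math. 55 (1990), 82--93.

\bibitem{meyer-reisner} M. Meyer, S. Reisner, \textit{Shadow systems and volumes of polar convex bodies}, Mathematika 53 (2006), 129--148.

\bibitem{OP} V.I. Oliker, L.D. Prussner, \textit{On the numerical solution of the equation $z_{xx}z_{yy}-z_{xy}^2=f$ and its discretizations, I}, Numer. Math. 54 (1988), 271--293.

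\bibitem{openai} OpenAI, \textit{The Mahler conjecture for general convex bodies} and \textit{Symplectic balls in symmetric polar products}, preprints, 2026, \url{github.com/openai/math}.

\bibitem{reisner} S. Reisner, \textit{Zonoids with minimal volume-product}, Math. Z. 192 (1986), 339--346.

\bibitem{salani} P. Salani, \textit{A Brunn--Minkowski inequality for the Monge--Amp\`ere eigenvalue}, Adv. Math. 194 (2005), 67--86.

\bibitem{schneider} R. Schneider, \textit{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{tso} K. Tso, \textit{On a real Monge--Amp\`ere functional}, Invent. Math. 101 (1990), 425--448.

\end{thebibliography}

\end{document}
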